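# The stability threshold of two-dimensional compressible Couette flow is $\nu^{5/6}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Couette flow for the 2D isentropic compressible Navier–Stokes equations is asymptotically stable, with enhanced dissipation and inviscid damping, under $H^4$ perturbations of size $c\nu^{5/6}$. The best previous size was $c\nu$, which had been suggested to be optimal. At amplitude $\alpha\nu^{5/6}$ we show that the sound waves amplified by the shear converge to solutions of a viscous Burgers equation. Their gradients exceed the linear bound by a factor $\gtrsim\alpha^{3/5}$, so the exponent $5/6$ is sharp for the stability estimates.

## 1. Introduction

On $(\mathbb R/\ell\mathbb Z)\times\mathbb R$ consider
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \rho(\partial_tv+v\cdot\nabla v)+\nabla P(\rho)=\nu\Delta v+(\beta-1)\nu\nabla\operatorname{div}v .$$
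Here $\beta>0$ is fixed, and $P$ is smooth near $1$ with $P'(1)=1$. Any fixed Mach number reduces to this case by a dilation that changes $\ell$. Constants may depend on $\ell,\beta,P$.

Write
$$\rho=1+b,\quad v=(y,0)+u,\quad u=(u^x,u^y),\quad d=\operatorname{div}u,\quad \omega=\partial_xu^y-\partial_yu^x.$$
Let $f_0$ be the $x$-average of $f$, let $f_\neq=f-f_0$, and let $\|\cdot\|$ be the $L^2$ norm. The transition threshold problem [BGM] asks how large the data may be, as $\nu\to0$, for the stability of the linearized flow to persist.

### Previous results

Antonelli, Dolce and Marcati [ADM] treated the linearized problem in 2D, where sound waves grow like $t^{1/2}$ until they are dissipated at $t\sim\nu^{-1/3}$. Zeng, Zhang and Zi [ZZZ] treated the linearized problem in 3D.

Huang, Li and Xu [HLX] proved nonlinear stability in 2D for data of size $\nu^{11/3}$. The best known 2D result, by Li, Wang and Zhang [LWZ], allows $H^4$ data of size $c\nu$. In 3D the best known size is $c\nu^{3/2}$ [LWXZ].

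In [LWZ, Remark 1.3] a formal count shows that the exponent should be at least $5/6$. It is then argued that $5/6$ is insufficient because of a further loss of $\nu^{1/6}$, and that the exponent $1$ seems optimal. We show that this loss can be avoided, and we prove the matching obstruction.

### New results

**Theorem 1 (stability).** There are $\nu_0,c_0,c,C>0$ such that if $0<\nu\le\nu_0$ and $\varepsilon:=\|(b,u)(0)\|_{H^4}\le c_0\nu^{5/6}$, then the solution is global and
$$\|\nabla^m(b,u)_\neq\|_{L^2\cap L^\infty}\le C\varepsilon\langle t\rangle^{m+1/2}e^{-c\nu^{1/3}t}\qquad(m=0,1),\tag{1.1}$$
$$\|\partial_y\Delta^{-1}\omega_\neq\|+\langle t\rangle\|\partial_x\Delta^{-1}\omega_\neq\|\le C\varepsilon\langle t\rangle^{-1/2}e^{-c\nu^{1/3}t},\tag{1.2}$$
$$\|(b_0,u^y_0,\omega_0)\|+\nu^{1/2}\|\nabla(b,u)\|_{L^\infty}\le C\varepsilon .\tag{1.3}$$
Moreover $\|(b,u^y,\nabla b,\nabla u)\|_{L^\infty}\to0$ as $t\to\infty$.

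Put $\Gamma=1+P''(1)/2$ and $\vartheta(t)=\frac12(t^2+\log t)$.

**Theorem 2 (dynamics at the threshold).** There is a bounded linear map $H^4\ni(b^\circ,u^\circ)\mapsto(\Phi_+^\circ,\Phi_-^\circ)\in L^2$ with the following property. Fix $\alpha,\tau>0$, and take the data $\varepsilon(b^\circ,u^\circ)$ with $\varepsilon=\alpha\nu^{5/6}$. For small $\nu$ the solution exists up to $t=\tau\nu^{-1/3}$, and at that time
$$\lim_{\nu\to0}\Big\|\frac{b\pm u^y}{2\varepsilon t^{1/2}}-\Phi_\pm\big(\tau,\,x-ty\pm\vartheta(t),\,y\mp t\big)\Big\|=0 .$$
Here $\Phi_\pm(\tau,X,Y)$ solves
$$\partial_\tau\Phi_\pm=\tfrac\beta2\tau^2\partial_X^2\Phi_\pm\pm\alpha\Gamma\tau^{3/2}\Phi_\pm\partial_X\Phi_\pm,\qquad\Phi_\pm(0)=\Phi_\pm^\circ .$$

**Theorem 3 (sharpness).** Assume $\Gamma\ne0$, as holds for every polytropic or isothermal gas. Suppose $(\Phi_+^\circ,\Phi_-^\circ)\neq0$. This condition defines an open dense subset of $H^4$, containing every $(0,\nabla\varphi)\in H^4$ with $\varphi_\neq\ne0$. Then there is $c>0$ such that, for all large $\alpha$, the solutions of Theorem 2 satisfy
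$$\liminf_{\nu\to0}\ \sup_{t\le\nu^{-1/3}}\frac{\|\nabla b_\neq(t)\|_{L^\infty}}{\varepsilon\nu^{-1/2}}\ge c\,\alpha^{3/5}.$$
Hence neither (1.1) nor (1.3) holds with $\nu$-independent constants on balls of radius $\gg\nu^{5/6}$, in any $H^N$ with $N\ge4$.

Sharpness here means amplification by an unbounded factor beyond the linear bound, in the spirit of [LMZ]. We do not claim that larger perturbations fail to relax eventually. We also do not claim the time-uniform $H^3$ bounds of [LWZ]. Heuristically these should fail for $\varepsilon\gg\nu$, since an $x$-independent sound wave then steepens at time $1/\varepsilon$.

### Method

We start from the scheme of [ZZZ] and [ADM]. It uses a good unknown combining vorticity and density, a Fourier weight that cancels the acoustic growth, and a Matsumura–Nishida cross term that passes enhanced dissipation to the density. We add three ingredients.

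1. Sound is measured at the $H^{-1/2}$ level in the physical frequency, and the leading nonlinear terms are kept in divergence form. The outer derivative then pays for the mismatch of weights responsible for the loss in [LWZ].
2. The norm slowly trades regularity in $y$ for decay of the nonzero modes.
3. The $x$-average is controlled by exact one-dimensional identities.

Theorem 2 follows by averaging out fast oscillations, as in [S]. Related Burgers equations were derived formally for waves in rotating discs in [GR, HP].

## 2. The equations

Throughout, $T=\nu^{-1/3}$ is large, $\mathbf e=(1,0)$, and $f^\perp=(-f^y,f^x)$. Set
$$\Sigma=\nu(\beta\nabla d+\nabla^\perp\omega),\qquad g=-\frac b{1+b},\qquad h(b)=\int_0^b\frac{P'(1+s)}{1+s}ds-b .$$
Then $h(b)=h_2b^2+O(b^3)$ with $h_2=\Gamma-\frac32$, and
$$\begin{aligned}(\partial_t+y\partial_x)b+d&=-\operatorname{div}(bu),\\ (\partial_t+y\partial_x)u+u^y\mathbf e+\nabla b&=-u\cdot\nabla u-\nabla h(b)+(1+g)\Sigma .\end{aligned}\tag{2.1}$$

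In the coordinates $(X,Y)=(x-ty,y)$ this is a symmetrizable hyperbolic–parabolic system with no coefficient growing in space. The standard local theory (see [MN]) gives a unique solution $(b,u)\in C_tH^4$ with $u\in L^2_tH^5$. It continues while its $H^4$ norm stays bounded and $\|b\|_\infty$ stays small. The energy identities below are justified by mollification.

Let $\xi=(k,\zeta)$ be the frequency dual to $(x,y)$, and put $r=|\xi|$ and $\eta=\zeta+kt$. We identify multipliers with their symbols. Let $\Pi$ be the projection onto $\{k=0,\ |\zeta|\le1\}$, and define
$$V=\Pi u^x,\quad w=u-V\mathbf e,\quad U=(b,w),\quad a=r^{-1}d,\quad q=\omega+b,\quad \Xi=q-\nu d .$$
The unknown $\Xi$ is from [ADM]. The function $V$ carries the lift-up growth and satisfies
$$\partial_yV=-\Pi\omega,\qquad\partial_tV=\Pi\big(-u^y+\omega u^y+(1+g)\Sigma^x\big).\tag{2.2}$$
Since $\operatorname{div}w=d$ and $\operatorname{curl}w=(1-\Pi)\omega$,
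$$|\hat a|\le|\hat w|\lesssim|\hat a|+(|\hat b|+|\hat\Xi|)/\langle r\rangle .\tag{2.3}$$

Put $\mathbf D=\partial_t+(y+V)\partial_x$. Take the divergence and the curl in (2.1), and use $w\cdot\nabla w=\nabla|w|^2/2+(\operatorname{curl}w)w^\perp$. This gives
$$\begin{aligned}\mathbf Db+d&=-\operatorname{div}(bw),\\ \mathbf Dd+2\partial_xw^y+\Delta b-\beta\nu\Delta d&=-\operatorname{div}N,\\ \mathbf D\Xi-\nu\Delta\Xi&=\operatorname{div}(H-qw+2\nu w^y\mathbf e),\end{aligned}\tag{2.4}$$
where
$$\phi=\tfrac12|w|^2+h(b),\qquad Q(f)=((1-\Pi)f)\,w^\perp-2(\Pi f)\,w^y\mathbf e,$$
$$N=\nabla\phi+Q(q)-Q(b)-g\Sigma,\qquad H=(1-\beta)\nu^2\nabla d-g\Sigma^\perp+\nu N .$$

## 3. Weights and product estimates

For a constant $\kappa\in(0,1]$ fixed in §4, let
$$\lambda=e^{-\kappa t/T},\qquad\mu=(\lambda^2+T^{-2})^{1/2},\qquad j=(\lambda^{-2}k^2+T^{-2}\zeta^2+\lambda^2\eta^2)^{1/2},$$
$$J=\langle j\rangle,\qquad K=\langle k,\zeta/T\rangle,\qquad L=\langle r/T\rangle,\qquad S=\mu^{-1/2}jJ^2 .$$
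For $k\ne0$ put $R=r$ and $B=S$. For $k=0$ put $R=(\mu^{-2}+\zeta^2)^{1/2}$ and $B=\mu^{1/2}S$. Finally set
$$A=SK^{3/2}R^{-1/2},\qquad M=SK^{3/2}L^{-1/2}.$$

At each time $j$ is a norm in $\xi$. For $k\ne0$ we have $j\approx J\gtrsim\lambda^{-1}$ and $|\eta|\lesssim J^2$. For $k=0$ we have
$$j=\mu|\zeta|,\qquad A=jJ^{3/2}K^{3/2},\qquad B=jJ^2.$$
In all cases
$$r\le Tj,\qquad L\le K\le J,\qquad K\le\langle r\rangle\lesssim R\le TL,\qquad r\le R\le r+T.$$
These imply
$$\begin{gathered}A\lesssim M\le T^{1/2}A,\qquad rA\le T^{1/2}LM,\qquad LS\le KS\le M\le T^{1/2}KS,\\ B\lesssim S\le T^{1/2}B,\qquad A\lesssim\langle r\rangle B .\end{gathered}\tag{3.1}$$

Write $|f|_1=\|\hat f\|_{L^1}$ and $\|f\|_W=|JK^{3/2}f|_1$. Direct integration gives
$$\|J^{-3/2}\mathbf 1_{k\ne0}\|_{L^2\cap L^\infty}\lesssim\lambda^{1/2},\qquad\|J^{-3/2}\mathbf 1_{k=0}\|_{L^2}\lesssim T^{1/2}.\tag{3.2}$$
Hence, by Cauchy–Schwarz,
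$$\mu^{-1/2}\|f_\neq\|_W\lesssim\|Mf\|,\quad|f_\neq|_1\lesssim\|Bf\|,\quad\|f_0\|_W\lesssim T^{1/2}(\|f_0\|+\|Af\|).\tag{3.3}$$

**Lemma 4.** We have
$$\begin{aligned}\|S(f_1f_2)\|&\lesssim\|Sf_1\|\,|f_2|_1+|f_1|_1\|Sf_2\|,\\ \|M(f_1f_2)\|&\lesssim\|Mf_1\|\,\|f_2\|_W+\|f_1\|_W\|Mf_2\|,\\ \|B(f_1f_2)\|&\lesssim\|Bf_1\|\big(|(f_2)_0|_1+\mu^{-1/2}|(f_2)_\neq|_1\big)+|f_1|_1\|Sf_2\| .\end{aligned}$$
If $\|b\|_W\le T^{-1/2}$, then $\|Mh(b)\|\lesssim\|b\|_W\|Mb\|$, $|g|_1\lesssim|b|_1$ and $\|Sg\|\lesssim\|Sb\|$.

*Proof.* Let $\xi=\xi_1+\xi_2$, and let a subscript $1$ or $2$ on a weight denote evaluation at $\xi_1$ or $\xi_2$. If $j_2\le j_1$, then $S\lesssim S_1$, $K\lesssim K_1K_2$ and $L^{\pm1}\lesssim L_1^{\pm1}L_2$. Therefore
$$L^mM\lesssim L_1^mM_1\,J_2K_2^{3/2}\qquad(m=0,1).\tag{3.4}$$
In the same region $B\lesssim S_1\lesssim\mu^{-1/2}B_1$, and $B\lesssim B_1$ if $k_2=0$. The region $j_1\le j_2$ is symmetric. Young's inequality gives the three product bounds. The geometric series gives the bounds on $g$.

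Write $h=h_2b^2+\tilde h(b)$ with $\tilde h=O(b^3)$. The norm $\mu^{1/2}\|KSf\|$ is comparable to the sum of $\|\mathcal Y\mathcal X^mf\|$ over $1\le m\le3$ and
$$\mathcal X\in\{\lambda^{-1}\partial_x,\ T^{-1}\partial_y,\ \lambda(\partial_y+t\partial_x)\},\qquad\mathcal Y\in\{1,\ \partial_x,\ T^{-1}\partial_y\}.$$
Expand $\mathcal Y\mathcal X^m\tilde h(b)$ by the chain rule, and put the factor with the most $\mathcal X$'s in $L^2$. Every other factor carries at most one $\mathcal X$, so it is $O(\|b\|_W)$ in $L^\infty$. Thus $\|KS\tilde h(b)\|\lesssim\|b\|_W^2\|KSb\|$. By (3.1), $\|M\tilde h(b)\|\lesssim T^{1/2}\|b\|_W^2\|Mb\|$, which suffices. ∎

Define
$$E^2=\|Ab\|^2+\|Aa\|^2+\|B\Xi\|^2,\qquad E_+^2=\|Ab\|^2+\|LAa\|^2+\|LB\Xi\|^2,$$
$$I^2=\|(b_0,u_0^y)\|^2+\|\Xi_0\|_{H^1}^2,\qquad\mathcal D=\nu\|\partial_y(b_0,u^y_0,\Xi_0)\|^2,$$
$$\Theta=T^2\big(\|U_0\|_W+\mu^{-1/2}\|U_\neq\|_W+E+I\big)+T^{5/2}|q|_1 .$$
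By (2.3), (3.1) and (3.3),
$$\|AU\|+\|Bq\|\lesssim E,\quad\|LAw\|\lesssim E_+,\quad\|U_0\|\lesssim I,\quad\Theta\lesssim T^{5/2}(E+I).\tag{3.5}$$
At $t=0$ we have $A\lesssim\langle r\rangle^4$ and $B\lesssim\langle r\rangle^3$, so $E+I\lesssim\|(b,u)(0)\|_{H^4}$.

**From now on we assume $\Theta\le T^{1/4}$.** Lemma 4 gives
$$\|M\phi\|+\|M(bw)\|+\|MQ(b)\|\lesssim\Theta T^{-3/2}E,\qquad\|B(qw)\|+\|BQ(q)\|\lesssim\Theta T^{-2}E.\tag{3.6}$$
Next, $|\hat\Sigma|\lesssim T^{-1}L^2|\hat w|+\nu(|\hat b|+|\hat q|)$. Hence $|\Sigma|_1\lesssim\Theta T^{-3}$ and $\|S\Sigma\|\lesssim T^{-1/2}E_+$. It follows that
$$\|S(g\Sigma)\|\lesssim\Theta T^{-5/2}E_+,\qquad\|SH\|\lesssim(\Theta+T^{-1})T^{-5/2}E_+ .\tag{3.7}$$
For the second bound we used $\nu^2\|Sr^2a\|\le T^{-7/2}E_+$ and
$$\|SN\|\lesssim T\|M\phi\|+\|MQ(b)\|+T^{1/2}\|BQ(q)\|+\|S(g\Sigma)\|.$$

## 4. The main energy inequality

**Proposition 5.** For suitable $\kappa$ there is a functional $\mathcal E\approx E^2$ such that
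$$\frac{d\mathcal E}{dt}+\frac cTE_+^2\le C\mathcal D+\frac CT\Theta^2E^2 .$$

### Step 1. The linear part

In this step we discard $V\partial_x$ and the right sides of (2.4), and we omit hats. A dot denotes $\partial_t-k\partial_\zeta$, so $\dot\eta=0$. Put $\sigma=\dot r/r=-k\zeta/r^2$ and $p=k^2/r^2$. Since $\Delta w^y=\partial_yd+\partial_x\omega$,
$$\dot b=-ra,\qquad\dot a=(\sigma-\beta\nu r^2)a+rb-\frac{2p}r\omega,\qquad\dot\Xi=-\nu r^2\Xi ,$$
with $\omega=\Xi-b+\nu ra$. Define
$$\gamma=\frac{\beta\nu r^2}{L^2},\qquad\chi=\frac{r\sigma}{2(1+r^2)}-\frac\gamma{2r},\qquad\mathsf e=|a|^2+|b|^2+2\chi\operatorname{Re}(a\bar b).$$
Then $\gamma\le\beta/T$, $|\chi|\le\frac14$ and $r|\chi|\lesssim1$. Differentiation gives
$$\begin{aligned}\dot{\mathsf e}-\sigma\mathsf e={}&-(2\beta\nu r^2-\gamma)|a|^2-\gamma|b|^2+\frac{\sigma(|a|^2-|b|^2)}{1+r^2}\\&+2(\dot\chi-\beta\nu r^2\chi)\operatorname{Re}(a\bar b)-\frac{4p}r\operatorname{Re}\big(\bar\omega(a+\chi b)\big).\end{aligned}\tag{4.1}$$
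We have $\sigma^2+|\dot\sigma|+|\sigma|/r\lesssim p$. So $|\dot\chi|\lesssim p$ and $r^2\chi^2\lesssim p+\gamma^2$. Young's inequality yields
$$\dot{\mathsf e}-\sigma\mathsf e+\tfrac12\big(\beta\nu r^2|a|^2+\gamma|b|^2\big)\le Cp\big(\mathsf e+\langle r\rangle^{-2}|\Xi|^2\big).$$
Set $\mathsf E=A^2\mathsf e+B^2|\Xi|^2$ and $\mathsf F=\nu r^2(A^2|a|^2+B^2|\Xi|^2)$.

*Modes $k\ne0$.* Let $\theta=-\zeta/k$, so that $\dot\theta=1$ and $p=\langle\theta\rangle^{-2}$. Let $p_T=T/(T^2+\theta^2)$. The factor $1/r$ in $A^2$ cancels the term $\sigma\mathsf e$. The logarithmic derivatives of $\mu,j,J,K$ are bounded in absolute value by
$$\frac\kappa T+\frac{|\theta|}{T^2+\theta^2}\le\frac{2\kappa}T+\frac{p_T}\kappa .$$
Using $A\lesssim\langle r\rangle B$, we get, with constants independent of $\kappa$,
$$\dot{\mathsf E}+c(\mathsf F+\gamma\mathsf E)\le C(p+\kappa/T+p_T/\kappa)\mathsf E.$$
Also $\gamma+p_T\gtrsim1/T$, by considering $r\ge T$ and $r\le T$ separately. We can therefore fix $\kappa$ so small that
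$$\dot{\mathsf E}+c(\mathsf F+\mathsf E/T)\le C_1(p+p_T)\mathsf E .$$

Let $G=e^{-\psi}$, where $\psi=0$ for $k=0$ and otherwise
$$\psi=C_1\,\frac{\arctan\theta+\arctan(\theta/T)}{1+(\delta\theta/T)^2}.$$
This is the bounded multiplier of [BGM, ZZZ], modified to be continuous across $k=0$. We have $G\approx1$ and $\dot\psi\ge C_1(p+p_T)-CC_1\delta/T$. Fixing $\delta$ small gives
$$(G^2\mathsf E)^{\displaystyle\cdot}+c(\mathsf F+\mathsf E/T)\le0.$$
For later use, $|d\psi/d\theta|\lesssim\min(\langle\theta\rangle^{-1},T\langle\theta\rangle^{-2})$. So, with $k$ regarded as a real variable, $\psi$ is locally Lipschitz on $\mathbb R^2\setminus\{0\}$ and
$$|\partial_k\psi|\lesssim T/r,\qquad|\partial_\zeta\psi|\lesssim1/r.\tag{4.2}$$

*Modes $k=0$.* Here $\sigma=p=0$, and both $\dot A/A$ and $\dot B/B$ are at most $\dot\mu/\mu=-\kappa\lambda^2/(T\mu^2)$. Write
$$\frac1T=\frac{\lambda^2}{T\mu^2}+\frac\nu{\mu^2}.$$
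If $j\ge1$, then $\nu/\mu^2\lesssim\gamma$. If $j\le1$, then $\nu\mu^{-2}\mathsf E\lesssim\nu\zeta^2(|a|^2+|b|^2+|\Xi|^2)$.

Put $\mathcal E=\sum_k\int G^2\mathsf E\,d\zeta$. Since $\nu r^2+1/T=L^2/T$, the linear terms contribute at most $-cE_+^2/T+C\mathcal D$ to $d\mathcal E/dt$.

### Step 2. A commutator estimate

With $\mathcal A=GA$, we claim
$$\|\nabla(\mathcal A(wb)-w\mathcal Ab)\|\lesssim T\big(\|w\|_W\|Ab\|+\|b\|_W\|LAw\|\big).\tag{4.3}$$
Let $\xi_1$ be the frequency of $b$ and $\xi_2$ that of $w$. We bound $r|\mathcal A-\mathcal A_1|$ in three cases.

* If $j_1\le j_2$, then $rA_1\le2TJ_2A_1$. By (3.1) and (3.4), $rA\lesssim TL_2A_2\,J_1K_1^{3/2}$.
* If $j_2\le j_1$ and $r\le10TJ_2$, then $R,R_1\lesssim TJ_2$. So $rA_1\lesssim TJ_2A_1$ and
$$rA\le SK^{3/2}R^{1/2}\lesssim K_2^{3/2}(RR_1)^{1/2}A_1\lesssim TJ_2K_2^{3/2}A_1 .$$
* If $r\ge10TJ_2$, then $r_2\le r/10$. Each of $j,J,K$ is at least $r/T$ and differs from its value at $\xi_1$ by at most $j_2$. Also $|R-R_1|\le2TJ_2$, and $|\psi-\psi_1|\lesssim TJ_2/r$ by (4.2). Hence $r|\mathcal A-\mathcal A_1|\lesssim TJ_2A_1$.

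Young's inequality proves (4.3).

### Step 3. The remaining terms

*Transport by $V$.* The functional $\mathcal E$ is a sum of forms $\operatorname{Re}\langle mf_1,f_2\rangle$ with $f_1,f_2\in\{b,d,\Xi\}$. As $V\partial_x$ is skew-adjoint, only the commutators $[m,V\partial_x]$ contribute. They act at fixed $k\ne0$ and shift $\zeta$ by at most $1$. The logarithms of $G,A,B,r$, and the function $\chi$, all have bounded $k\partial_\zeta$-derivative. So the contribution is $\lesssim|\partial_yV|_1E^2\lesssim\Theta T^{-2}E^2$.

*The term $\operatorname{div}(bw)$.* It is paired with $\mathcal A^2(b+\chi a)$. The part with $\chi a$ is $\lesssim\|M(bw)\|E$. For the other part use (4.3) and
$$|\langle\operatorname{div}(w\mathcal Ab),\mathcal Ab\rangle|\lesssim\|d\|_\infty E^2\lesssim T\|w\|_WE^2 .$$
The total is $\lesssim\Theta EE_+/T$.

*The term $\operatorname{div}N$.* Since $\|LA(a+\chi b)\|\lesssim E_+$, it contributes at most $CE_+\|L^{-1}AN\|$. By (3.1), (3.6) and (3.7),
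$$\|L^{-1}AN\|\lesssim T^{1/2}\|M\phi\|+\|MQ(b)\|+T\|BQ(q)\|+T\|S(g\Sigma)\|\lesssim\frac\Theta T(E+T^{-1/2}E_+).$$

*The right side of the $\Xi$ equation.* It contributes at most $CTE_+\|B(H-qw+2\nu w^y\mathbf e)\|$. We bound this using (3.6), (3.7) and $\nu\|Bw\|\lesssim T^{-5/2}E$.

The four contributions add up to at most
$$\frac CT\Big(\Theta EE_++(1+\Theta)T^{-1/2}E_+^2\Big).$$
Since $\Theta\le T^{1/4}$, Young's inequality proves Proposition 5. ∎

## 5. The $x$-average

**Proposition 6.** There is a functional $\mathcal I$, equal to a quantity $\approx I^2$ plus $O(T^{-2}IE)$, such that
$$\frac{d\mathcal I}{dt}+c\mathcal D\le\frac CT(\Theta+\Theta^2+T^{-2})E_+^2 .$$

*Proof.* Put $n=1+b_0$, $z=u_0^y$ and $\varpi=\Xi_0/n$. A prime on a function of $y$ denotes $\partial_y$. From §3, for $m=1,2$,
$$\begin{gathered}\|\partial_y^m(U_0,\Xi_0)\|\lesssim T^mE,\qquad\|\nabla^mU\|\lesssim T^{m+1/2}E,\qquad\|\Sigma\|\lesssim T^{-1/2}E,\\ \|(U,\Xi_0)\|_\infty+T^{-1}\|\nabla U\|_\infty+E+I\lesssim\Theta T^{-2}.\end{gathered}\tag{5.1}$$
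Let $[f]=\|f_\neq\|_{L^2\cap L^\infty}+\|(\partial_y+t\partial_x)f_\neq\|$. Since $|\eta|\lesssim J^2$ for $k\ne0$, we have $[U]\lesssim T^{1/2}E$ and $[q]\lesssim E$. Under an $x$-average, $\partial_y$ may be replaced by $\partial_y+t\partial_x$. Hence
$$\|(f_\neq\tilde f_\neq)_0\|_{H^1}\lesssim\|f_\neq\|_\infty[\tilde f]+\|\tilde f_\neq\|_\infty[f].\tag{5.2}$$

Averaging (2.1) and (2.4) gives
$$\partial_tn+(nz)'=F_1,\qquad\partial_tz+zz'+\frac{(P(n))'-\beta\nu z''}n=F_2,$$
$$n(\partial_t\varpi+z\varpi')=\nu\varpi''+F_3'-\varpi F_1,$$
where
$$\begin{aligned}F_1&=-(b_\neq w^y_\neq)_0',\\ F_2&=-\big(\tfrac12|w_\neq|^2+h(b)-h(b_0)\big)_0'-(\omega_\neq w^x_\neq)_0+\big((g(b)-g(b_0))\Sigma^y\big)_0,\\ F_3&=H^y_0-(q_\neq w^y_\neq)_0-\nu zz'+\nu(b_0\Xi_0/n)' .\end{aligned}$$

**Bounds on the sources.** By Taylor's formula, $(h(b)-h(b_0))_0$ is the average of $b_\neq^2$ times a smooth function of $(b_0,b_\neq)$. So (3.3), (5.1) and the argument for (5.2) give
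$$\|F_1\|+\|F_2\|\lesssim TE^2,\qquad\|F_1\|_\infty\lesssim T\|U_\neq\|_W^2\lesssim T^2E^2 .$$
We also have
$$\|F_3\|_{H^1}+\|\varpi F_1\|\lesssim(\Theta+T^{-1})T^{-2}E_+,\tag{5.3}$$
by the following four bounds.

* $\|(H_0^y)'\|\le T^{1/2}\|SH\|$, and (3.7) applies.
* $\|H^y\|\lesssim\nu^2\|\nabla^2w\|+\|b\|_\infty\|\Sigma\|+\nu\|U\|_\infty\|\nabla U\|$, because $N^y=w\cdot\nabla w^y+\partial_yh(b)-g\Sigma^y$. Now use (5.1).
* $\|(q_\neq w^y_\neq)_0\|_{H^1}\lesssim\Theta T^{-2}E$ by (5.2).
* The last two terms of $F_3$ are $O(\nu\Theta E)$ in $H^1$ by (5.1), and $\|\varpi F_1\|\lesssim ITE^2\le\Theta^2T^{-3}E$.

**Density and velocity.** Let $\mathcal P''(n)=P'(n)/n$ with $\mathcal P(1)=\mathcal P'(1)=0$. The physical energy identity is
$$\frac d{dt}\int\Big(\frac{nz^2}2+\mathcal P(n)\Big)+\beta\nu\|z'\|^2=\int\Big(\frac{z^2}2+\mathcal P'(n)\Big)F_1+nzF_2\lesssim ITE^2\le\frac{\Theta E^2}T .$$
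Also $\|\partial_tb_0+z'\|+\|\partial_tz+b_0'\|\lesssim(1+\Theta)E/T$. Therefore
$$\frac d{dt}\int zb_0'+\tfrac12\|b_0'\|^2\le2\|z'\|^2+C(1+\Theta)^2E^2/T^2 .$$

**Potential vorticity.** The transport terms cancel exactly in the identities
$$\frac12\frac d{dt}\int n\varpi^2=-\nu\|\varpi'\|^2-\int F_3\varpi'-\frac12\int F_1\varpi^2,$$
$$\frac12\frac d{dt}\int\frac{\varpi'^2}n=-\int\Big(\frac{\varpi'}n\Big)'\,\frac{\nu\varpi''+F_3'-\varpi F_1}n-\frac12\int\frac{F_1\varpi'^2}{n^2}.$$
By Young's inequality,
$$\frac d{dt}\int\Big(n\varpi^2+\frac{\varpi'^2}n\Big)+\nu\|\varpi'\|^2\lesssim\frac{(\|F_3\|_{H^1}+\|\varpi F_1\|)^2}\nu+\nu\|b_0'\varpi'\|^2+\|F_1\|_\infty I^2 .$$
By (5.1) and (5.3), the right side is $\lesssim(\Theta^2+T^{-2})E_+^2/T$.

Finally, $\|\Xi_0'\|\lesssim\|\varpi'\|+\|b_0'\|$ and $\|\Xi_0\|_{H^1}\approx\|\varpi\|_{H^1}$. The proposition follows with
$$\mathcal I=\int\Big(\frac{nz^2}2+\mathcal P(n)+\frac{\beta\nu}4zb_0'+n\varpi^2+\frac{\varpi'^2}n\Big)dy .\qquad∎$$

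## 6. Proof of Theorem 1

Fix $C_2$ large and put $\mathcal F=\mathcal E+C_2\mathcal I$. For large $T$ we have $\mathcal F\approx E^2+I^2$. By Propositions 5 and 6, as long as $\Theta$ is below a small fixed constant,
$$\frac{d\mathcal F}{dt}+\frac cTE_+^2\le0 .$$
Then $E+I\lesssim\varepsilon$, and (3.5) gives $\Theta\lesssim T^{5/2}\varepsilon\le c_0$. For small $c_0$ this closes a continuity argument.

For fixed $\nu$, $E+I$ controls $\|U\|_{H^4}$, and $\|V\|$ grows at most linearly by (2.2). So the solution is global, with $E+I\lesssim\varepsilon$ for all time.

*Proof of (1.1).* We have $r\lesssim\langle t\rangle J$: for $t\le T$ use $\lambda\approx1$, and for $t\ge T$ use $r\le TJ$. Thus $r^m/A\lesssim\langle t\rangle^{m+1/2}J^{-3/2}$ for $k\ne0$ and $m=0,1$. Now apply (3.2).

*Proof of (1.2).* For $k\ne0$ and $0\le s\le\frac32$ we claim
$$(|k|/r)^s\lesssim\langle t\rangle^{-s}\lambda^{1/2}S .$$
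If $\lambda\ge1/T$, then $S\gtrsim\lambda^{-1/2}J^3$ and $|k|/r\lesssim\langle\eta/k\rangle/\langle t\rangle\lesssim J^2/\langle t\rangle$. If $\lambda\le1/T$, then $S\gtrsim\lambda^{-3}\gtrsim\langle t\rangle^{3/2}\lambda^{-1/2}$. This proves the claim. Apply it with $s=\frac12$ and $s=\frac32$, using $\|Sr^{-1/2}\omega_\neq\|\lesssim\|Ab\|+\|Bq\|\lesssim\varepsilon$.

*Proof of (1.3).* Use the bound on $E+I$, the identity $\omega_0=\Xi_0-b_0+\nu d_0$, and
$$\|\nabla(b,u)\|_\infty\lesssim T\|U\|_W+|q|_1\lesssim T^{3/2}\varepsilon.$$

*Convergence.* We have $\int_0^\infty\mathcal E\,dt<\infty$. Also $d\mathcal E/dt\le C\mathcal E/T$, because $\mathcal D\lesssim E^2/T$. Hence $E\to0$. The $L^\infty$ convergence of the averages follows from (5.1) and $\|f\|_\infty^2\lesssim\|f\|\|f'\|$. That of the nonzero modes follows from (1.1). ∎

## 7. Proof of Theorem 2

Fix $(b^\circ,u^\circ)$, $\alpha$ and $\tau_1>0$. Let $\Theta_*$ be a constant, chosen in Step 5, which exceeds the $\nu$-independent bound on $\Theta(0)$ given by (3.5). Let $[0,t_*]\subset[0,\tau_1T]$ be the maximal interval on which $\Theta\le\Theta_*$.

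In this section constants may depend on all these fixed quantities. We use the coordinates $(X,Y)=(x-ty,y)$, also for Sobolev norms. Thus $\partial_y=\partial_Y-t\partial_X$.

On $[0,t_*]$ we have $\mu\approx1$, $J\approx\langle k,\eta\rangle$, $\varepsilon\lesssim\langle t\rangle^{-5/2}$ and $\nu\lesssim\langle t\rangle^{-3}$. Proposition 5, the bound $\mathcal D\lesssim E^2/T$ and Gronwall's inequality give
$$E^2+T^{-1}\int_0^{t_*}E_+^2\,dt\lesssim\varepsilon^2.$$
Proposition 6 then gives $I\lesssim\varepsilon$. Using also (2.2), we obtain
$$\begin{gathered}\|U_\neq\|_{H^{5/2}}\lesssim\varepsilon\langle t\rangle^{1/2},\qquad\|U_0\|_{H^{5/2}}+\|(q,\Xi)\|_{H^3}\lesssim\varepsilon,\\ \|\Sigma\|\lesssim\varepsilon\langle t\rangle^{-1/2},\qquad\|H\|\lesssim\varepsilon\langle t\rangle^{-5/2},\qquad\|V\|_{H^3}\lesssim\varepsilon\langle t\rangle.\end{gathered}\tag{7.1}$$

### Step 1. Diagonalization

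Let $t\ge1$. The definition of $q$ reads
$$t\partial_Xu^x=(q-b-\partial_Xu^y+\partial_Yu^x)_\neq .$$
Hence $\|u^x_\neq\|_{H^{3/2}}\lesssim\varepsilon t^{-1/2}$. Insert this identity and (7.1) into (2.1). Up to errors $O(\varepsilon/t)$ in $L^2$,
$$\begin{aligned}\partial_tb_\neq+\partial_yu^y_\neq&=t^{-1}(b+\partial_Xu^y)_\neq+t\partial_X(b_\neq u^y_\neq),\\ \partial_tu^y_\neq+\partial_yb_\neq&=\beta\nu t^2\partial_X^2u^y+t\partial_X\big(\tfrac12(u^y_\neq)^2+h_2b_\neq^2\big).\end{aligned}$$
Indeed, the omitted nonlinear terms are $O(\varepsilon^2t^{3/2})$, the omitted linear viscous terms are $O(\nu\varepsilon t^{3/2})$, and $t^{-1}(q+\partial_Yu^x)_\neq=O(\varepsilon/t)$. Similarly, (2.4) gives
$$\partial_t\Xi=\nu t^2\partial_X^2\Xi+t\partial_X(\Xi u^y_\neq)+O_{H^{-1}}(\varepsilon t^{-3/2}).$$

Introduce three families $s\in\{+,-,v\}$:
$$Z_\pm=\frac{(b\pm u^y)_\neq}{2\varepsilon t^{1/2}},\qquad Z_v=\frac\Xi\varepsilon,\qquad(c_\pm,\beta_\pm)=(\pm1,\tfrac\beta2),\qquad(c_v,\beta_v)=(0,1).$$
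Set
$$\mathcal T_s=\partial_t+c_s(\partial_Y-\vartheta'\partial_X),\qquad\mathcal B_s(\tau,f)=\beta_s\tau^2\partial_X^2f+c_s\alpha\Gamma\tau^{3/2}f\partial_Xf .$$
The equations become
$$\mathcal T_sZ_s=T^{-1}\mathcal B_s(t/T,Z_s)+\mathcal O_s+O_{H^{-1}}(t^{-3/2}),$$
where
$$\mathcal O_\pm=\frac{(1\mp\partial_X)Z_\mp}{2t}-\frac\beta2\nu t^2\partial_X^2Z_\mp\pm\frac{2h_2-1}4\varepsilon t^{3/2}\partial_X(Z_\mp^2+2Z_+Z_-),$$
$$\mathcal O_v=\varepsilon t^{3/2}\partial_X\big(Z_v(Z_+-Z_-)\big).$$
In particular, $Z_s=O_{H^2}(1)$ and $\mathcal T_sZ_s=O_{H^{-1}}(1/t)$.

### Step 2. Averaging

Each term of $\mathcal O_s$ has the form $c(t)\partial_X^m(f_1f_2)$ with $m\le2$ and $|c|+t|c'|\lesssim1/t$. Here $f_1\in\{1,Z_s\}$ and $f_2\in\{Z_l,(Z_l^2)_\neq\}$ for some $l\in\{+,-\}$ with $l\ne s$.

Multiplication by an $H^2$ function is bounded on $H^{-1}$. So $\mathcal T_sf_1$ and $\mathcal T_lf_2$ are $O_{H^{-1}}(1/t)$. Since $f_2$ has zero mean in $X$,
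$$\mathcal T_s\partial_X^{-1}f_2=(c_l-c_s)\vartheta'f_2+O_{H^{-1}}(1).$$
Therefore
$$c(t)f_1f_2=\mathcal T_s\Big(\frac{c(t)f_1\partial_X^{-1}f_2}{(c_l-c_s)\vartheta'}\Big)+O_{H^{-1}}(t^{-2}),$$
and the expression in parentheses is $O_{H^2}(t^{-2})$.

Write $Z_s(t,X,Y)=\Psi_s(t,X+c_s\vartheta,Y-c_st)$. Integrating, we get for $1\le t_1\le t\le t_*$
$$\Psi_s(t)=\Psi_s(t_1)+\int_{t_1/T}^{t/T}\mathcal B_s(\tau,\Psi_s(T\tau))\,d\tau+\mathcal R_s(t),\qquad\|\mathcal R_s\|_{H^{-3}}\lesssim t_1^{-1/2}.\tag{7.2}$$

### Step 3. The limiting profiles

On bounded time intervals the right sides of (2.1) are $o(\varepsilon)$ in $L^2$. By the $L^2$ energy estimate and interpolation, $\varepsilon^{-1}(b,u)$ converges there in $H^1$ to the solution of the linearized inviscid system with data $(b^\circ,u^\circ)$. Denote the corresponding limit of $\Psi_s$ by $\Psi_s^{\rm lin}$. It depends only on $(b^\circ,u^\circ)$.

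Temporarily take $\alpha$ so small that §6 gives $t_*=\tau_1T$. Let $\nu\to0$ in (7.2) with $t_1,t$ fixed. We find that $\Psi_s^{\rm lin}(t)$ is Cauchy in $H^{-3}$ as $t\to\infty$, and bounded in $H^2$. It therefore has an $L^2$ limit, which we call $\Phi_s^\circ$.

We have $\Phi_v^\circ=\operatorname{curl}u^\circ+b^\circ\in H^3$. The profiles $\Phi_\pm^\circ$ have zero mean in $X$. They depend linearly on the data, and boundedly by (1.1). The bound $\|AU\|\lesssim\varepsilon$ gives
$$\big\|\langle k,\eta\rangle^3|k|^{3/2}(t/r)^{1/2}\hat\Psi_\pm^{\rm lin}(t)\big\|\lesssim1.$$
As $r/t\to|k|$, Fatou's lemma shows $\partial_X\Phi_\pm^\circ\in H^3$.

Return to general $\alpha$. Let $\Phi_s$ solve $\partial_\tau\Phi_s=\mathcal B_s(\tau,\Phi_s)$ with $\Phi_s(0)=\Phi_s^\circ$. These solutions are global and keep the regularity just stated. Indeed, the maximum principle bounds $\|\Phi_\pm\|_\infty$, and absorbing one derivative by the viscosity gives
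$$\frac d{d\tau}\|\partial_X^m\Phi_\pm\|_{H^3}^2\lesssim\tau\|\partial_X^m(\Phi_\pm^2)\|_{H^3}^2\qquad(m=0,1).$$
The tame product estimate closes this first for $m=0$ and then for $m=1$.

### Step 4. Convergence

Let $\mathbb P_\Lambda$ be the projection onto $\langle k,\eta\rangle\le\Lambda$, and put
$$f(\tau)=\mathbb P_\Lambda\big(\Psi_s(T\tau)-\Phi_s(\tau)-\mathcal R_s(T\tau)\big).$$
By (7.2), $\partial_\tau f=\mathbb P_\Lambda(\mathcal B_s(\tau,\Psi_s)-\mathcal B_s(\tau,\Phi_s))$. Pair this with $f$ and absorb $\partial_Xf$ by the viscosity. Since $\Psi_s$ and $\Phi_s$ are bounded in $H^2\subset L^\infty$,
$$\frac d{d\tau}\|f\|^2\lesssim\|\Psi_s-\Phi_s\|^2+\|\partial_X\mathbb P_\Lambda\mathcal R_s\|^2\lesssim\|f\|^2+\Lambda^{-4}+\Lambda^8t_1^{-1}.$$
Apply Gronwall's inequality from $\tau=t_1/T$. Let $\nu\to0$, then $t_1\to\infty$, then $\Lambda\to\infty$. With an empty supremum read as zero, this yields
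$$\lim_{t_1\to\infty}\ \limsup_{\nu\to0}\ \sup_{t_1\le t\le t_*}\|\Psi_s(t)-\Phi_s(t/T)\|=0.\tag{7.3}$$

### Step 5. Closing the bootstrap

Let $\tilde\Phi_\pm=\Phi_\pm(t/T,X\pm\vartheta,Y\mp t)$. By (7.1), (7.3), the bound on $u^x_\neq$, and the convergence on bounded intervals,
$$\frac U{\varepsilon T^{1/2}}-(t/T)^{1/2}\big(\tilde\Phi_++\tilde\Phi_-,\ 0,\ \tilde\Phi_+-\tilde\Phi_-\big)\to0,\qquad\frac q\varepsilon-\Phi_v(t/T)\to0$$
in $L^2$, uniformly on $(0,t_*]$.

We now estimate $\Theta$. The term $T^2(E+I)$ tends to zero. Frequencies with $\langle k,\eta\rangle>\Lambda$ contribute $O(\Lambda^{-1/2})$ to the other terms, by Cauchy–Schwarz and the bounds $\|MU\|\lesssim\varepsilon T^{1/2}$ and $\|Bq\|\lesssim\varepsilon$.

On the remaining frequencies, $L^2$ convergence implies $L^1$ convergence. There, once $T\ge\Lambda$, we also have $JK^{3/2}\le C(\tau_1)\langle k,\eta\rangle\langle k\rangle^{3/2}$. Letting $\nu\to0$ and then $\Lambda\to\infty$ gives
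$$\limsup_{\nu\to0}\sup_{[0,t_*]}\Theta\le C(\tau_1)\,\alpha\sup_{\tau\le\tau_1}\big(\|\partial_X\Phi_+\|_{H^3}+\|\partial_X\Phi_-\|_{H^3}+\|\Phi_v\|_{H^3}\big).$$
The right side does not depend on $\Theta_*$, so we may choose $\Theta_*$ larger than it. Then $t_*=\tau_1T$ for small $\nu$. Theorem 2 follows from (7.3) and $\|U_0\|\lesssim\varepsilon$. ∎

## 8. Proof of Theorem 3

**Nontrivial profiles.** Take the data $(0,\nabla\varphi)$ with $\varphi_\neq\ne0$. The linearized inviscid solution has $q=0$, that is, $\omega=-b$. Identity (4.1) with $\nu=\gamma=0$ gives $|\dot{\mathsf e}-\sigma\mathsf e|\le Cp\,\mathsf e$. Since $\int p\,dt\le\pi$, the ratio $\mathsf e/r$ stays comparable to its initial value for each $(k,\eta)$ with $k\ne0$.

By Fatou's lemma, $\liminf_{t\to\infty}t^{-1}\|(b,u)_\neq\|^2>0$. As $u_\neq^x\to0$, we get $(\Phi_+^\circ,\Phi_-^\circ)\ne0$. The kernel of the map in Theorem 2 is thus a proper closed subspace, so its complement is open and dense.

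**Steepening.** Say $\Phi_+^\circ\ne0$; the other case is identical. Fix $Y$ with $\Phi_+^\circ(\cdot,Y)\ne0$, and put $\Phi=\Phi_+(\cdot,\cdot,Y)$. The maximum principle gives Oleinik's inequality
$$-\Gamma\partial_X\Phi\le\frac5{2\alpha}\tau^{-5/2}.$$
Since $\Phi$ is periodic with zero mean, $\|\Phi(\tau)\|_\infty\le C\alpha^{-1}\tau^{-5/2}$. So at least half of $\|\Phi\|_{L^2_X}^2$ is dissipated by a time $\tau_\alpha=C'\alpha^{-2/5}$. For large $\alpha$ we have $\tau_\alpha\le1$.

The norm $\|\partial_X\Phi\|_{L^1_X}$ is nonincreasing. The energy identity therefore gives, with constants independent of $\alpha$,
$$1\lesssim\int_0^{\tau_\alpha}\tau^2\|\partial_X\Phi\|_{L^2_X}^2d\tau\lesssim\int_0^{\tau_\alpha}\tau^2\|\partial_X\Phi\|_\infty d\tau\lesssim\tau_\alpha^{3/2}\sup_{\tau\le\tau_\alpha}\tau^{3/2}\|\partial_X\Phi\|_\infty .$$
Hence $\tau^{3/2}\|\partial_X\Phi_+(\tau)\|_\infty\ge c\alpha^{3/5}$ for some $\tau\in(0,1]$.

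**Return to the fluid.** At $t=\tau T$ let
$$f_\nu(X,Y)=\varepsilon^{-1}t^{-1/2}b_\neq(t,X-\vartheta,Y+t).$$
By Theorem 2, $f_\nu\rightharpoonup\Phi_+(\tau)$ weakly in $L^2$, because the other wave is translated by $2t\to\infty$ in $Y$. The function $\nu^{1/2}\varepsilon^{-1}\partial_yb_\neq$ is a translate of
$$\tau^{3/2}(t^{-1}\partial_Y-\partial_X)f_\nu,$$
which tends to $-\tau^{3/2}\partial_X\Phi_+(\tau)$ in distributions. Lower semicontinuity of the $L^\infty$ norm gives the stated lower bound.

Finally, either (1.1) or (1.3) would imply $\|\nabla b_\neq\|_\infty\le C\nu^{-1/2}\|(b,u)(0)\|_{H^4}$. Take a smooth compactly supported $\varphi$ as above. For every $\alpha$, a ball of radius $\gg\nu^{5/6}$ in $H^N$ contains $\alpha\nu^{5/6}(0,\nabla\varphi)$ once $\nu$ is small. Taking $\alpha$ large contradicts that bound. ∎

## References

[ADM] P. Antonelli, M. Dolce, P. Marcati, *Linear stability analysis of the homogeneous Couette flow in a 2D isentropic compressible fluid*, Ann. PDE 7 (2021); arXiv:2101.01696.

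[BGM] J. Bedrossian, P. Germain, N. Masmoudi, *On the stability threshold for the 3D Couette flow in Sobolev regularity*, Ann. of Math. 185 (2017), 541–608.

[GR] J. Goodman, R. Rafikov, *Planetary torques as the viscosity of protoplanetary disks*, arXiv:astro-ph/0010576.

[HLX] F. Huang, R. Li, L. Xu, *Nonlinear stability threshold for compressible Couette flow*, arXiv:2409.01142.

[HP] T. Heinemann, J. Papaloizou, *A weakly nonlinear theory for spiral density waves excited by accretion disc turbulence*, arXiv:1109.2907.

[LMZ] H. Li, N. Masmoudi, W. Zhao, *A dynamical approach to the study of instability near Couette flow*, arXiv:2203.10894.

[LWXZ] R. Li, F. Wang, L. Xu, Z. Zhang, *Nonlinear stability threshold for 3D compressible Couette flow*, arXiv:2605.07538.

[LWZ] M. Li, C. Wang, Z. Zhang, *Nonlinear stability of 2-D Couette flow for the compressible Navier–Stokes equations at high Reynolds number*, arXiv:2508.07291.

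[MN] A. Matsumura, T. Nishida, *The initial value problem for the equations of motion of viscous and heat-conductive gases*, J. Math. Kyoto Univ. 20 (1980), 67–104.

[S] S. Schochet, *Fast singular limits of hyperbolic PDEs*, J. Differential Equations 114 (1994), 476–512.

[ZZZ] L. Zeng, Z. Zhang, R. Zi, *Linear stability of the Couette flow in the 3D isentropic compressible Navier–Stokes equations*, arXiv:2105.10200.
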